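\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{conjecture}[equation]{Conjecture}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}

\title{A lossless $L^6$ estimate for the periodic Airy equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bourgain proved in 1993 that a periodic solution of the Airy equation with
frequencies at most $N$ has $L^6$ norm $O_\epsilon(N^\epsilon)$ times the
$L^2$ norm of its initial value. We remove the factor $N^\epsilon$, so that
$\{(n,n^3):n\in\Z\}$ is a $\Lambda(6)$ set. More generally, we prove the
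lossless discrete restriction conjecture of Hughes and Wooley for all $p\le6$
and all the plane polynomial curves that it covers.

The arithmetic input is Vojta's height inequality, as proved in a recent
preprint of OpenAI. For the Airy equation it is needed on only one explicit
variety.
\end{abstract}

\maketitle

The main purpose of this note is to prove that
\[
 \int_0^1\!\!\int_0^1\Bigl|\sum_n a(n)e^{2\pi i(nx+n^3t)}\Bigr|^6dx\,dt
 \le C\Bigl(\sum_n|a(n)|^2\Bigr)^3
\]
for all finitely supported $a\colon\Z\to\C$, with an absolute constant $C$.
The question goes back to Bourgain's work on the KdV equation \cite{B2}, where
the constant grows slowly with the largest frequency. With $n^2$ in place of
$n^3$ the inequality is false \cite{B1}, so a proof has to use more than
curvature.

The classical way to prove such an inequality is to bound the number of
representations of a point as a sum of three frequencies \cite{R}. Here the
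representations are points on an elliptic curve, and their number is
unbounded. We show that the number becomes bounded if one counts only points
whose height is comparable to that of the curve. A relation among six
frequencies can be divided into halves in several ways. For a general relation
some division yields a curve of large enough height, and the degenerate
relations can be classified.

Section 1 fixes notation and states the diophantine results that we quote.
Section 2 gives the conjecture, the earlier work, and the main theorem.
Section 3 contains a combinatorial reduction, and applies it to all curves
other than the cubic. The cubic occupies Section 4.

\section{Notation}

We write $\T=\R/\Z$ and $e(t)=e^{2\pi it}$. Varieties are defined over $\Q$
unless another field is named. If $z=(z_1,\dots,z_6)$ and
$J\subseteq\{1,\dots,6\}$, then $z_J=(z_i)_{i\in J}$, and $J^c$ is the
complement of $J$. A \textbf{cone} is a closed subset of affine space that is
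stable under scalar multiplication.

For a nonzero tuple $x$ of at least two rational numbers, $h(x)$ is the
logarithmic height of the corresponding point of \emph{projective} space.
Thus $h(x)$ is unchanged by scaling, and does not increase when coordinates
are omitted. For $\lambda\in\Q$ we put $h(\lambda)=h(1:\lambda)$. If $D$ is a
divisor on a smooth projective variety, then $h_D$ is a height function for
$D$, defined up to $O(1)$. When $D$ is effective, $h_D$ is bounded below
outside its support.

\begin{theorem}[Vojta's inequality; {\cite[Thm.~A]{O}}]\label{vojta}
Let $X$ be a smooth projective variety over a number field $k$, let $K_X$ be
a canonical divisor, let $A$ be a big divisor, and let $\epsilon>0$. Then
\[
 h_{K_X}(P)\le\epsilon\,h_A(P)+O(1)
\]
for all $P\in X(k)$ outside some proper Zariski-closed subset of $X$.
\end{theorem}

This was conjectured in \cite[Conj.~3.4.3]{V1}. The theorem of \cite{O} is
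the more general inequality \cite[Conj.~2.3]{V2}, of which we have stated the
case of rational points and empty boundary divisor. The preprint \cite{O} is
very recent. We use nothing from it except the above statement, so our
results can also be read as consequences of that statement.

On a variety of general type one may take $A=K_X$, and conclude that the
rational points are not Zariski dense. This is the hypothesis of
\cite[Thm.~1.1]{CHM}, which then gives:

\begin{theorem}[Caporaso--Harris--Mazur]\label{chm}
For each $g\ge2$, the number of rational points on a smooth geometrically
irreducible curve of genus $g$ over $\Q$ is bounded in terms of $g$.
\end{theorem}

Finally, let $Y\subseteq\A^6$ be closed and irreducible. The \textbf{rank} of
$J\subseteq\{1,\dots,6\}$ is the transcendence degree of the subfield
$\Q(z_J)$ of $\Q(Y)$, and $J$ is \textbf{independent} if its rank is $|J|$.
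By Edmonds' theorem on matroids \cite{E}, the set $\{1,\dots,6\}$ is a union
of two independent sets if and only if
\begin{equation}\label{edmonds}
 |J|\le2\operatorname{rank}J\qquad\text{for all }J.
\end{equation}

\section{The conjecture}

\begin{quote}\itshape
From now on $\phi=(\phi_1,\phi_2)$ is a pair of polynomials with integer
coefficients, of degrees $1\le k_1<k_2$, with $k_2\ge3$.
\end{quote}

For finitely supported $a\colon\Z\to\C$ and $\alpha\in\T^2$, let
\[
 Ea(\alpha)=\sum_n a(n)\,e\bigl(\alpha_1\phi_1(n)+\alpha_2\phi_2(n)\bigr).
\]
Replacing $\phi_1,\phi_2$ by two independent integer linear combinations does
not change the $L^p$ norms of $Ea$. Hence pairs of equal degree $\ge3$ with
linearly independent derivatives are covered as well.

\begin{conjecture}[Hughes--Wooley {\cite[Conjs.~1.1 and 3.3]{HW}}]\label{conj}
For each $p\ge1$, and for $a$ supported in $[-N,N]$,
\[
 \|Ea\|_{L^p(\T^2)}\ll_{\phi,p}
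 \bigl(1+N^{\frac12-\frac{k_1+k_2}p}\bigr)\|a\|_{\ell^2}.
\]
\end{conjecture}

For $\phi(n)=(n,n^3)$ and $p\le8$ this had been conjectured by Hu and Li
\cite{HL}. For that curve, Bourgain \cite[(8.37)]{B2} obtained the case $p=6$
with an additional factor $N^\epsilon$, which comes from the divisor function.
The same bound with loss holds for all $\phi$; see \cite[Thm.~3.1]{HW}. When
$a$ is identically $1$ on $[-N,N]$, the sixth moment for $(n,n^3)$ is known
without loss, by Vaughan and Wooley \cite{VW} and de la Bret\`eche \cite{Br}.
Hughes and Wooley proved the conjecture for $(n,n^3)$ when $p>10$, and Lai and
Wu \cite{LW} have recently improved the bound at $p=8$. Vojta's inequality has
already been applied to the related problem of eigenfunctions on the two-torus
\cite{T}.

Our result is the following.

\begin{theorem}\label{main}
There is a constant $C=C(\phi)$ such that
\[
 \|Ea\|_{L^6(\T^2)}\le C\|a\|_{\ell^2}
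\]
for all finitely supported $a\colon\Z\to\C$. In particular,
Conjecture~\ref{conj} holds for $1\le p\le6$.
\end{theorem}

For $(n,n^3)$, six is the largest even integer below the critical exponent
$8$. We prove nothing about Conjecture~\ref{conj} for $p>6$. The condition
$k_2\ge3$ cannot be dropped, since for $(n,n^2)$ the best constant is
$\gg(\log N)^{1/6}$ \cite{B1}.

Taking $\phi_1(n)=n$ gives the Strichartz form of the theorem.

\begin{corollary}
Let $\psi\in\Z[x]$ have degree at least $3$. For $f\in L^2(\T)$, let
$u(x,t)=\sum_n\hat f(n)e(nx+\psi(n)t)$. Then
$\|u\|_{L^6(\T^2)}\ll_\psi\|f\|_{L^2(\T)}$.
\end{corollary}

When $\psi(n)=n^3$, the function $u$ solves the Airy equation
$4\pi^2u_t+u_{xxx}=0$ with initial value $f$.

In that case the theorem does not follow from a bound on the number of
representations, even if a hypersurface of exceptions is allowed:

\begin{proposition}\label{example}
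Let $G\in\Q[x_1,x_2,x_3]$ be nonzero. The number of $x\in\Z^3$ with
\[
 x_1+x_2+x_3=b_1,\qquad x_1^3+x_2^3+x_3^3=b_2,\qquad G(x)\ne0
\]
is unbounded as $(b_1,b_2)$ varies.
\end{proposition}

\begin{proof}
For general $b$ the two equations define an affine part of a smooth plane
cubic, which we make into an elliptic curve using the point $(1:-1:0)$ at
infinity. The points $x\in\A^3$ having order at most $12$ on their own curve
are not Zariski dense. By Mazur's theorem \cite{M}, there is thus an
$x\in\Q^3$ of infinite order with $G(x)\ne0$. Its curve has infinitely many
rational points at which $G\ne0$. Take any finite number of them, and multiply
them by a sufficiently large common denominator.
\end{proof}

We now restate Theorem~\ref{main}. Call a set $\Sigma\subseteq\Q^6$
\textbf{light} if the sums
\[
 \sum_{z\in\Sigma}c_1(z_1)\cdots c_6(z_6)
\]
are bounded as $c_1,\dots,c_6$ range over the functions $\Q\to\R_{\ge0}$ of
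$\ell^2$ norm at most $1$. Subsets and finite unions of light sets are light.
Lightness is also preserved when a bijection of $\Q$ is applied to each
coordinate separately.

Given signs $\sigma_1,\dots,\sigma_6\in\{\pm1\}$, let $Z\subseteq\A^6$ be
defined by
\begin{equation}\label{Z}
 \sigma_1\phi(z_1)+\dots+\sigma_6\phi(z_6)=0.
\end{equation}
If $\sigma=(1,1,1,-1,-1,-1)$, then orthogonality gives
\[
 \|Ea\|_{L^6}^6\le\sum_{z\in Z(\Q)\cap\Z^6}|a(z_1)\cdots a(z_6)|.
\]
It will therefore suffice to show that $Z(\Q)$ is light.

\section{The easier cases}

In this section we prove:

\begin{theorem}\label{easy}
If $(k_1,k_2)\ne(1,3)$, then $Z(\Q)$ is light.
\end{theorem}

The first three lemmas hold for all $\phi$ and all signs, and will be used
again in Section 4.

We say that $J$ \textbf{determines} a set $\Sigma\subseteq\Q^6$ if the fibers
of the map $z\mapsto z_J$ on $\Sigma$ have bounded cardinality. The following
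is a form of the argument in \cite{R}.

\begin{lemma}\label{cs}
If two disjoint sets $J$ and $J'$ both determine $\Sigma$, then $\Sigma$ is
light.
\end{lemma}

\begin{proof}
Let $R$ bound the fibers of both maps. Since all $c_i\le1$, the
Cauchy--Schwarz inequality gives
\[
 \sum_{z\in\Sigma}\prod_{i=1}^6c_i(z_i)
 \le\Bigl(\sum_{z\in\Sigma}\prod_{i\in J}c_i(z_i)^2\Bigr)^{1/2}
    \Bigl(\sum_{z\in\Sigma}\prod_{i\in J'}c_i(z_i)^2\Bigr)^{1/2}\le R.
 \qedhere
\]
\end{proof}

\begin{lemma}\label{pair}
Let $Y\subseteq\A^6$ be closed and irreducible. There are disjoint independent
sets $J$ and $J'$, each with at most three elements, such that every $z_i$
with $i\notin J\cup J'$ is algebraic over both $\Q(z_J)$ and $\Q(z_{J'})$.
\end{lemma}

\begin{proof}
Among pairs of disjoint independent sets with at most three elements each,
choose one for which $|J|+|J'|$ is maximal. Suppose that $i\notin J\cup J'$
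and that $J\cup\{i\}$ is independent. Maximality forces $|J|=3$, and then
$|J'|\le2$. Since $J\cup\{i\}$ has rank $4$, it contains an index $j$ such
that $J'\cup\{j\}$ is independent. The pair $(J\cup\{i\})\setminus\{j\}$,
$J'\cup\{j\}$ contradicts maximality. The same argument applies with $J$ and
$J'$ interchanged.
\end{proof}

For $I\subseteq\{1,\dots,6\}$, define $\pi_I\colon\A^I\to\A^2$ by
$\pi_I(x)=\sum_{i\in I}\sigma_i\phi(x_i)$. Call $I$ \textbf{rigid} if there
is a nonzero polynomial $G$ such that the fibers of $\pi_I$ on
$\{x\in\Q^I:G(x)\ne0\}$ have bounded cardinality.

Every set with at most two elements is rigid. For $|I|\le1$ this is clear.
For $|I|=2$, let $G$ be the Jacobian determinant of $\pi_I$, which is nonzero
because $1\le k_1<k_2$, and apply B\'ezout's theorem.

\begin{lemma}\label{determine}
Let $Y\subseteq Z$ be closed and irreducible, and let $J$, $J'$ be as in
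Lemma~\ref{pair}. If both are rigid, then $Y$ has a dense open subset $U$ such
that $U(\Q)$ is light.
\end{lemma}

\begin{proof}
For each $i\notin J\cup J'$, choose a nontrivial polynomial equation for $z_i$
over $\Q[z_J]$. Let $G$ be the polynomial in the definition of rigidity for
$J'$. Since $J'$ is independent, $G(z_{J'})$ is not identically zero on $Y$.
Remove from $Y$ its zeros, and the zeros of the leading coefficients of the
chosen equations.

On what remains, a value of $z_J$ leaves boundedly many possibilities for the
coordinates outside $J\cup J'$. By \eqref{Z}, each of them fixes
$\pi_{J'}(z_{J'})$, and so leaves boundedly many rational values of $z_{J'}$.
Thus $J$ determines the set of rational points of a dense open subset of $Y$.
The same holds for $J'$, and Lemma~\ref{cs} applies on the intersection of the
two open sets.
\end{proof}

\begin{lemma}\label{genus}
If $(k_1,k_2)\ne(1,3)$, then every set $I$ with three elements is rigid.
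\end{lemma}

\begin{proof}
Renumber so that $I=\{1,2,3\}$. The map $\pi_I$ is dominant, so its fiber
$C_b$ over a general point $b=(b_1,b_2)$ is a smooth curve, of degree at most
$k_1k_2$. We claim that $C_b$ is geometrically irreducible of genus at least
$2$. Granting this, take $G=g\circ\pi_I$, where $g\ne0$ vanishes at the
exceptional values of $b$. The lemma then follows from Theorem~\ref{chm}.

First let $k_1=1$ and $k=k_2\ge4$. After an affine change in $b$, we may assume
that $\phi_1(x)=x$ and $\phi_2(x)=x^k+\gamma x^{k-1}+\cdots$. Homogenizing with
a variable $t$ gives a curve of degree $k$ in the plane
$\sum\sigma_ix_i=b_1t$. At a singular point with $t=0$, there would be a number
$\mu$ with
\[
 kx_i^{k-1}=\mu\quad(i=1,2,3),\qquad
 \gamma\sum\sigma_ix_i^{k-1}=-\mu b_1.
\]
Here $\mu\ne0$, so $b_1=-\gamma\sum\sigma_i/k$. For general $b$ the projective
plane curve is therefore smooth. Hence it is geometrically irreducible, of
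genus at least $3$.

Now let $k_1\ge2$. For a large prime $\ell$ and $\alpha\in\F_\ell^2$, put
$S(\alpha)=\sum_{x\in\F_\ell}e(\alpha\cdot\phi(x)/\ell)$. Weil's bound gives
$S(\alpha)\ll\sqrt\ell$ for $\alpha\ne0$, so the variety
$\{\pi_I(x)=\pi_I(y)\}\subseteq\A^6$ has
\[
 \ell^{-2}\sum_\alpha|S(\alpha)|^6=\ell^4+O(\ell^3)
\]
points over $\F_\ell$. By the Lang--Weil estimate it has only one geometric
component of dimension $4$. If the general $C_b$ were geometrically reducible
there would be at least two, according as $x$ and $y$ lie on the same
component of $C_b$ or not. Thus $C_b$ is geometrically irreducible.

Two of the three signs agree, say $\sigma_1=\sigma_2$. Interchanging $x_1$ and
$x_2$ gives an involution of $C_b$, whose fixed points are the solutions of
\[
 2\sigma_1\phi(x)+\sigma_3\phi(y)=b.
\]
The leading forms of these two equations have no common nontrivial zero, since
$|y/x|$ cannot equal both $2^{1/k_1}$ and $2^{1/k_2}$. For general $b$ there
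are therefore exactly $k_1k_2\ge6$ solutions. By the Hurwitz formula, the genus
$g_b$ of $C_b$ satisfies $2g_b-2\ge-4+6$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{easy}]
By Lemmas~\ref{determine} and~\ref{genus}, every irreducible closed subset of
$Z$ has a dense open subset whose rational points form a light set. By
noetherian induction, $Z(\Q)$ is a finite union of light sets.
\end{proof}

\section{The harder case}

Let $(k_1,k_2)=(1,3)$ and $\sigma=(1,1,1,-1,-1,-1)$. For some $\rho\in\Q$, the
polynomials $1,\phi_1,\phi_2$ span the same space as $1,x+\rho,(x+\rho)^3$.
The substitution $z_i\mapsto\sigma_i(z_i+\rho)$ preserves lightness. We may
therefore assume from now on that $\phi(x)=(x,x^3)$ and that all signs are
$+1$, so that $Z$ is given by
\[
 z_1+\dots+z_6=z_1^3+\dots+z_6^3=0.
\]
This is the cone over the Segre cubic. It is irreducible of dimension $4$. The
following statement will complete the proof of Theorem~\ref{main}.

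\begin{theorem}\label{hard}
The set $Z(\Q)$ is light.
\end{theorem}

By Proposition~\ref{example}, triples are no longer rigid. Our substitute is
Lemma~\ref{small}, which bounds the number of points of small height on a
fiber. As in \cite{CHM} and \cite{A}, it is obtained from a fibered power of
the family. This power is not of general type, but its canonical divisor is
positive in the direction of the base, and that suffices for points of small
height. We then go through the irreducible cones in $Z$ by dimension. Heights
are needed only on $Z$ itself and on its coordinate hyperplane sections, where
the two determining sets will be chosen according to the point.

For a tuple $x$ with nonzero sum, put
\[
 \beta(x)=\frac1{24}\Bigl(1-\frac{\sum x_i^3}{(\sum x_i)^3}\Bigr).
\]
This is unchanged by scaling. For $z\in Z$ we have
\begin{equation}\label{sym}
 \sum_{i\in J}z_i=-\sum_{i\in J^c}z_i\qquad\text{and}\qquad
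 \beta(z_J)=\beta(z_{J^c}),
\end{equation}
the latter whenever these sums are nonzero. For a triple $x$, let
\[
 u=\frac{x_2+x_3}{2\sum x_i},\qquad v=\frac{x_1+x_3}{2\sum x_i}.
\]
These are affine coordinates on the complement of the line $\sum x_i=0$ in
$\PP^2$. The identity
$(\sum x_i)^3-\sum x_i^3=3(x_1+x_2)(x_2+x_3)(x_3+x_1)$ shows that
\begin{equation}\label{beta}
 \beta(x)=\frac{(x_1+x_2)(x_2+x_3)(x_3+x_1)}{8(x_1+x_2+x_3)^3}=F(u,v),
\end{equation}
where $F(u,v)=uv(1-u-v)$. Let $E_\lambda$ be the affine curve $F=\lambda$. Its
projective closure is a smooth cubic unless $\lambda=0$ or $\lambda=1/27$, and
in those two cases its only singularities are nodes.

Let $W$ be the variety of tuples $(\lambda,P_1,\dots,P_7)$ with
$\lambda\ne0,1/27$ and all $P_i\in E_\lambda$. It is smooth and geometrically
irreducible, of dimension $8$. Let $X$ be a projective desingularization of its
closure in $\PP^1\times(\PP^2)^7$ that is an isomorphism over $W$. Let
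$f\colon X\to\PP^1$ be the morphism given by $\lambda$.

\begin{lemma}\label{canonical}
The divisor $K_X-f^*[\infty]$ is linearly equivalent to an effective divisor.
\end{lemma}

\begin{proof}
Let $\theta=dv/F_u$. For $\lambda\ne0,1/27$ this is a holomorphic differential
on the projective closure of $E_\lambda$, and
\[
 s(\lambda)=\int_{E_\lambda(\C)}|\theta\wedge\bar\theta|
\]
is continuous in $\lambda$.

Let $\lambda$ tend to $\lambda_0\in\{0,1/27\}$. Near a node there are local
coordinates with $F-\lambda_0=\xi\eta$, and $\theta$ is a unit times
$d\xi/\xi$. Away from the nodes the family of projective cubics is smooth.
Hence $s(\lambda)\ll\log(1/|\lambda-\lambda_0|)$.

For large $\lambda$, write $\lambda=\mu^3$ and $(u,v)=\mu(u',v')$. The curve
becomes $u'v'(\mu^{-1}-u'-v')=1$, and $\theta$ becomes $\mu^{-1}$ times the
corresponding differential for this equation. These curves tend to the smooth
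cubic $u'v'(u'+v')=-1$. Hence $s(\lambda)\ll|\lambda|^{-2/3}$.

Let $\Theta=d\lambda\wedge\theta_1\wedge\dots\wedge\theta_7$, where $\theta_i$
is $\theta$ on the $i$th factor. This is a nonzero regular form of top degree
on $W$, defined over $\Q$. Up to a constant factor, the squared $L^2$ norm of
$\lambda^j\Theta$ is
\[
 \int_\C|\lambda|^{2j}s(\lambda)^7\,|d\lambda\wedge d\bar\lambda|.
\]
This is finite for $j=0$ and $j=1$, since $2-14/3<-2$. A square-integrable
meromorphic form of top degree has no poles. Thus $\Theta$ and $\lambda\Theta$
are both regular on $X$. Since $f^*[0]$ and $f^*[\infty]$ have disjoint
supports, the divisor of $\Theta$ is at least $f^*[\infty]$.
\end{proof}

\begin{lemma}\label{small}
For each $C>0$ there is an $R$ such that, for every $\lambda\in\Q$, the set
\[
 S_\lambda=\bigl\{x\in\PP^2(\Q):\textstyle\sum x_i\ne0,\
   \beta(x)=\lambda,\ h(x)\le C(h(\lambda)+1)\bigr\}
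\]
has at most $R$ elements.
\end{lemma}

\begin{proof}
Each $S_\lambda$ is finite, so we may disregard finitely many values of
$\lambda$, including $0$ and $1/27$. By \eqref{beta}, we may view $S_\lambda$
as a subset of $E_\lambda(\Q)$.

Let $A$ be the pull-back of $\mathcal O(1,\dots,1)$ to $X$; it is big. By
Lemma~\ref{canonical} and Theorem~\ref{vojta} with $\epsilon=1/(2+14C)$, there
is a proper closed subset $T\subset W$ such that
\[
 h(\lambda)\le\epsilon\Bigl(h(\lambda)+\sum_{i=1}^7h(P_i)\Bigr)+O(1)
\]
for all $(\lambda,P_1,\dots,P_7)\in W(\Q)\setminus T$. If all $P_i$ lie in
$S_\lambda$, then the right-hand side is at most $\frac12h(\lambda)+O(1)$, so
$h(\lambda)$ is bounded. Consequently
$\{\lambda\}\times S_\lambda^7\subseteq T$ for all but finitely many $\lambda$.

Choose a polynomial $G$ in $\lambda,u_1,v_1,\dots,u_7,v_7$ that vanishes on $T$
but not identically on $W$. For all but finitely many $\lambda$, it does not
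vanish identically on $\{\lambda\}\times E_\lambda^7$. On the other hand, a
polynomial of degree $d$ that vanishes at more than $3d$ points of the
irreducible cubic $E_\lambda$ vanishes on all of it. Applying this to the seven
factors in turn, we find that $|S_\lambda|\le3\deg G$ for all but finitely many
$\lambda$.
\end{proof}

A triple with nonzero sum is recovered from its image in $\PP^2$ and its sum.
Lemma~\ref{small} and \eqref{sym} therefore have the following consequence.

\begin{lemma}\label{use}
Let $|I|=3$, let $C>0$, and let $\Sigma\subseteq Z(\Q)$. Suppose that
\[
 \sum_{i\in I}z_i\ne0\qquad\text{and}\qquad
 h(z)\le C\bigl(h(\beta(z_I))+1\bigr)
\]
for all $z\in\Sigma$. Then both $I$ and $I^c$ determine $\Sigma$, and $\Sigma$
is light.
\end{lemma}

\begin{proof}
Given $z_I$, we know the sum of $z_{I^c}$ and the number
$\lambda=\beta(z_{I^c})$. Since $h(z_{I^c})\le h(z)$, the image of $z_{I^c}$ in
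$\PP^2$ lies in $S_\lambda$. Thus $I$ determines $\Sigma$. By \eqref{sym} the
hypothesis is symmetric in $I$ and $I^c$, so Lemma~\ref{cs} applies.
\end{proof}

Next we show that a general point of $Z$ admits such a triple $I$.

\begin{lemma}\label{four}
There is a dense open subset $U\subseteq Z$ such that $U(\Q)$ is light.
\end{lemma}

\begin{proof}
For $j=3,4,5$ let $\beta_j=\beta(z_1,z_2,z_j)$, regarded as a rational function
on the Segre cubic threefold. We claim that these three functions are
algebraically independent.

Let $\zeta_1,\zeta_2$ be the roots of $\zeta^2+\zeta+2$. Then
$\zeta_1+\zeta_2=-1$ and $\zeta_1^3+\zeta_2^3=5$, so
\[
 P=(\zeta_1:\zeta_2:1:1:1:-2)
\]
lies on the threefold. Moreover
$(\zeta_1+\zeta_2)(\zeta_1+1)(\zeta_2+1)=-2\ne0$. By \eqref{beta}, each
$1/\beta_j$ is regular near $P$, and vanishes there exactly when
$z_1+z_2+z_j=0$. These three linear equations, together with $\sum z_i=0$,
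define the line
\[
 (z_1:z_2:w:w:w:-2w),\qquad w=-z_1-z_2,
\]
which passes through $P$. On this line $\sum z_i^3=3w(z_1z_2-2w^2)$, which is
not identically zero. Thus $P$ is an isolated point of a fiber of
$(1/\beta_3,1/\beta_4,1/\beta_5)$. This map is therefore generically finite,
which proves the claim.

Each ratio $z_i/z_1$ now satisfies a nontrivial polynomial equation with
coefficients in $\Q[\beta_3,\beta_4,\beta_5]$. Let $U$ be the open set where
$z_1$, the three sums $z_1+z_2+z_j$, and the leading coefficients of these
equations are nonzero. The height of a root of a nonzero polynomial exceeds the
height of its tuple of coefficients by at most $\log2$. Hence there is a
constant $C$ such that
\[
 h(z)\le C\Bigl(\max_{j=3,4,5}h(\beta_j(z))+1\Bigr)
 \qquad\text{for all }z\in U(\Q).
\]
Divide $U(\Q)$ into three parts according to where the maximum is attained.
Each part is light by Lemma~\ref{use}.
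\end{proof}

\begin{lemma}\label{three}
Let $Y\subseteq Z$ be an irreducible cone of dimension $3$. Then $Y$ has a
dense open subset $U$ such that $U(\Q)$ is light.
\end{lemma}

\begin{proof}
Suppose first that no coordinate vanishes identically on $Y$. We verify
\eqref{edmonds}. A nonzero coordinate on a cone is transcendental, so nonempty
sets have positive rank. If three coordinates of a point of $Z$ are fixed, the
other three lie on a curve, because $x^3+y^3+(b-x-y)^3$ is nonconstant for
every $b$. Hence every set with three elements has rank at least
$\dim Y-1=2$. Finally, any five coordinates determine the sixth, so every set
with five elements has rank $3$.

By Edmonds' theorem, there is a triple $I$ such that $z_I$ and $z_{I^c}$ are
both transcendence bases of $\Q(Y)$. Both projections have fibers of bounded
cardinality on a dense open subset of $Y$, and Lemma~\ref{cs} applies.

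Now suppose that a coordinate, say $z_6$, vanishes on $Y$. The set
$Z\cap\{z_6=0\}$ is the cone over the Clebsch cubic surface, which is smooth
and irreducible; so it equals $Y$. Let $U\subseteq Y$ be the set where
$z_1\ne0$ and $z_1+z_j\ne0$ for $2\le j\le5$. It is dense, since the surface is
not a plane. For $z\in U(\Q)$ we have $h(z)\le\sum_{j=2}^5h(z_j/z_1)$. Thus
$U(\Q)$ is the union of the four sets
\[
 \Sigma_j=\{z\in U(\Q):h(z)\le4h(z_j/z_1)\}.
\]
With $t=z_j/z_1$, we have $\beta(z_1,z_j,z_6)=t/(8(1+t)^2)$, and this number
has height $2h(t)+O(1)$. Therefore Lemma~\ref{use} applies to $\Sigma_j$ with
$I=\{1,j,6\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{hard}]
We show by noetherian induction that $Y(\Q)$ is light for every cone
$Y\subseteq Z$. The irreducible components of a cone are cones, so we may
assume that $Y$ is irreducible.

There is a dense open subset $U\subseteq Y$ such that $U(\Q)$ is light. For
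$\dim Y=4$ this is Lemma~\ref{four}, and for $\dim Y=3$ it is
Lemma~\ref{three}. If $\dim Y\le2$, then all independent sets have at most two
elements and are therefore rigid, so Lemma~\ref{determine} applies.

Let $U'=\bigcup_{t\in\Q^\times}tU$. Since $Y$ is noetherian, this open set is
the union of finitely many of the sets $tU$. Hence $U'(\Q)$ is light. The
complement $Y\setminus U'$ is a cone properly contained in $Y$, so its rational
points form a light set by the inductive hypothesis. Thus $Y(\Q)$ is light.
\end{proof}

Theorems~\ref{easy} and~\ref{hard} together give Theorem~\ref{main}.

\end{document}
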